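\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\QQ}{\mathbb Q}\newcommand{\EE}{\mathbb E}
\newcommand{\F}{\mathcal F}\newcommand{\C}{\mathcal C}\newcommand{\LL}{\mathcal L}
\newcommand{\Ds}{\mathsf D}\newcommand{\un}{\mathbf 1}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}\DeclareMathOperator{\dv}{div}

\title{The Einstein relation for a driven sphere\\ among infinitely many Brownian hard spheres}
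\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study infinitely many Brownian hard spheres in $\R^d$, $d\ge3$, at small positive density, one of which is pulled by a constant force. We prove the Einstein relation, in mean and almost surely: the long-time velocity of this sphere, divided by the force, tends to the self-diffusion coefficient as the force vanishes. The main tool is an estimate on long chains of spheres which holds out of equilibrium, for every state with small Fisher information.
\end{abstract}

\section{Introduction}

In this work, we study the response of a colloidal suspension to a weak force acting on one of its particles. Einstein's relation~\cite{Ei} predicts that the mobility of that particle equals, in suitable units, its diffusivity in the absence of the force. In a suspension both quantities are lowered by collisions, and the driven particle carries with it a permanent distortion of the medium. This is the setting of active microrheology~\cite{SB}, whose basic model is a system of Brownian hard spheres.

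\medbreak
The equilibrium dynamics of infinitely many such spheres was constructed by H.~Tanemura~\cite{Ta}, see also~\cite{FRT}. It was extended to mixtures of spheres and small particles by M.~Fradon and A.~Zass~\cite{FZ}. Building on~\cite{KV}, H.~Osada~\cite{Os1,Os2} proved that a tagged sphere is diffusive, with a positive self-diffusion coefficient.

Much less is known about mobility, whose mathematical study goes back to~\cite{FGL}. J.~Lebowitz and H.~Rost~\cite{LR} established the Einstein relation, for a wide class of models, when a force $\lambda$ acts during a time of order $\lambda^{-2}$. On that time scale the driven process stays contiguous to the equilibrium one. The relation proper, in which time goes to infinity first, has been proved for environments with a spectral gap~\cite{KO} and for static environments with finite range of dependence~\cite{GMP}. A medium of conserved particles has neither property. The results we know for such media concern simple exclusion processes, whose equilibria are product measures: see~\cite{LOV} for the subdiffusive one-dimensional case, and M.~Loulakis~\cite{Lo1,Lo2} for $d\ge3$. The latter is the closest earlier work. To our knowledge, the question has remained open for interacting Brownian particles in $\R^d$.

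\medbreak
Our aim is to settle it for hard spheres in dimension $d\ge3$, at all densities below a positive threshold. The hard core creates a specific obstacle. Over an infinite time the force supplies an infinite amount of work, which could in principle build a large blocked structure around the driven sphere. Locally blocked configurations exist at arbitrarily low density, at least in the plane~\cite{Ka,HN}.

We start from the idea on which the construction in~\cite{FZ} rests, and which has its roots in~\cite{Ta,FRT}. Long chains of neighbouring spheres are improbable because each new link has little room, so that the system splits into finite clusters. In addition, time reversal eliminates the collision local times. Both arguments are used there under a reversible law, and we adapt them to the driven system.

\medbreak
In Section~\ref{sec:rev}, time reversal reduces the problem to two static propositions. In Section~\ref{sec:chain} we prove the chain estimate out of equilibrium, and in Section~\ref{sec:static} we deduce the two propositions from it. Four lemmas are proved in the appendix.

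\subsection{Allowed configurations around a tagged sphere}

Let $d\ge3$. Spheres have diameter $1$ and are identified with their centres. A subset of $\R^d$ is \emph{allowed} if its points are at mutual distance at least $1$. Let $\mu$ be the hard-sphere Gibbs measure with activity $z>0$. We take $z$ small, so that $\mu$ is unique, hence isometry invariant and tail trivial~\cite{Ru}. Constants $C$ depend only on $d$ and $z$, and $C_R$ may also depend on $R$.

An \emph{environment} is a set $\eta\not\ni0$ such that $\bar\eta:=\eta\cup\{0\}$ is allowed; the sphere at $0$ is \emph{tagged}. The equilibrium law of the environment is the Palm measure $\pi:=\mu(\,\cdot\mid\eta\cap B(0,1)=\emptyset)$, with expectation $E$. A point $y$ is \emph{free} if $\dist(y,\bar\eta)\ge1$. The Georgii--Nguyen--Zessin formula reads
\begin{equation}\label{gnz}
E\sum_{y\in\eta}F(y,\eta\setminus y)=z\int E\big[\un_{y\text{ free}}F(y,\eta)\big]dy .
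\end{equation}
We write $\Delta_yF(\eta):=\un_{y\text{ free}}\,(F(\eta\cup y)-F(\eta))$.

Partition $\R^d$ into axis-parallel cubes of side $1/d$, called \emph{cells}. Each holds at most one centre. A finite set $\Gamma$ of cells is \emph{occupied} if each of its cells contains a point of $\eta$. By~\eqref{gnz},
\begin{equation}\label{eqchain}
\pi(\Gamma\text{ is occupied})\le z^{|\Gamma|}.
\end{equation}

A \emph{field} is a family $\psi(\eta)=(\psi_x(\eta))_{x\in\bar\eta}$ of vectors of $\R^d$. We put $\psi\cdot\psi'=\sum_x\psi_x\cdot\psi_x'$, and denote by $\mathcal H$ the Hilbert space of fields with scalar product $E[\psi\cdot\psi']$. A function is \emph{local} if it depends only on the spheres in some ball. For a local field, we also require $\psi_x=0$ outside that ball. The field $\mathbf e_j$ equals the basis vector $e_j$ at the tagged sphere and $0$ elsewhere.

Let $\mathcal S$ be the space of local functions which are smooth in the positions of the spheres, up to and including contact. For $\varphi\in\mathcal S$, the field $\nabla\varphi$ has components $\nabla_x\varphi$, $x\in\eta$, and $\nabla_0\varphi=-\sum_{x\in\eta}\nabla_x\varphi$. The closure of these fields in $\mathcal H$ is denoted by $\mathcal H_0$.

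Weak gradients are defined in the laboratory frame. Put the tagged sphere at $x_0$, let $\xi$ be the set of the others, and write $F(x_0,\xi)=F(\xi-x_0)$. The translates of $\pi$ integrate to the measure
\[
\Pi(dx_0,d\xi)=\text{const}\cdot\un_{\xi\cup x_0\text{ allowed}}\,dx_0\,\mu(d\xi).
\]
Given the configuration outside a ball and the number of spheres inside, $\Pi$ is a multiple of Lebesgue measure on the allowed positions. Derivatives are taken in the sense of distributions in these coordinates. The \emph{Fisher information} of a probability density $f$ with respect to $\pi$ is
\[
I(f):=E\big|\nabla\sqrt f\big|^2 .
\]

\subsection{Dynamics with a driven sphere}

Label the spheres by $i\ge0$, the tagged one being $0$, and let $(W_i)$ be independent Brownian motions. The tagged sphere is given the drift $\lambda e_1$:
\begin{equation}\tag{$\mathcal S^\lambda$}\label{sde}
\begin{cases}
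dX_i=dW_i+\lambda\un_{i=0}\,e_1\,dt+\sum_{j\ne i}(X_i-X_j)\,dL_{ij},\qquad |X_i-X_j|\ge1\ \ (i\neq j),\\
L_{ij}=L_{ji}\text{ is continuous, non-decreasing, and grows only when }|X_i-X_j|=1.
\end{cases}
\end{equation}
We use the following known facts about the case $\lambda=0$.

\begin{proposition}[\cite{Ta,FRT}; see also Sections 3.3 and A.4 of \cite{FZ}]\label{known}
For $\mu$-almost every initial configuration, $(\mathcal S^0)$ has a strong solution, unique in the class of paths of~\cite{Ta}. Only finitely many spheres visit a bounded set in a bounded time. If the initial law is $\mu$, the joint law of the unlabelled trajectories on $[0,t]$ and of the measures $dL_{ij}$ is invariant under translations and under time reversal.
\end{proposition}

Let $\PP$ be the law of this solution when $X_0(0)=0$ and the other spheres start from $\pi$. Let $\PP^\lambda$ have density $\exp(\lambda e_1\cdot W_0(t)-\lambda^2t/2)$ with respect to $\PP$ on each interval $[0,t]$. By Girsanov's theorem, the process solves~\eqref{sde} under $\PP^\lambda$. The environment at time $s$ is $\eta_s:=\{X_i(s)-X_0(s):i\ge1\}$.

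\subsection{Main results}

\begin{definition}
The \emph{self-diffusion coefficient} is $\Ds:=\inf_{\varphi\in\mathcal S}E|\mathbf e_1+\nabla\varphi|^2$.
\end{definition}

\begin{theorem}\label{th1}
For every $d\ge3$ there is $z_0>0$ such that, for $0<z\le z_0$,
\[
\lim_{\lambda\downarrow0,\ t\to\infty}\frac{\EE^\lambda[X_0(t)]}{\lambda t}=\Ds\,e_1,
\qquad\qquad
\lim_{t\to\infty}\frac{\EE[(e_1\cdot X_0(t))^2]}{t}=\Ds .
\]
The first limit is a joint one, with no relation imposed between $\lambda$ and $t$.
\end{theorem}

In particular, one may let $t\to\infty$ first. The relation also holds path by path.

\begin{theorem}\label{th2}
Under the same assumptions, for each $\eps>0$ there is $c>0$ such that
\[
\PP^\lambda\Big(\Big|\frac{X_0(t)}{\lambda t}-\Ds\,e_1\Big|>\eps\Big)\le2d\,e^{-c\lambda^2t}
\qquad\text{for }0<\lambda\le c,\ t\ge1/c .
\]
For these $\lambda$, $\limsup_{t\to\infty}|X_0(t)/(\lambda t)-\Ds\,e_1|\le\eps$ holds $\PP^\lambda$-almost surely.
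\end{theorem}

Both theorems rest on an extension of~\eqref{eqchain}. Given weights $w(\Gamma)\ge0$ on the non-empty finite sets of cells, put
\[
Z(\eta):=\sum_\Gamma w(\Gamma)\un_{\Gamma\text{ occupied}},\qquad Z[\beta]:=\sum_\Gamma w(\Gamma)\beta^{|\Gamma|}.
\]

\begin{theorem}\label{th3}
Let $\beta>0$ be small enough, depending only on $d$, and let $z\le\beta/16$. For all weights $w$ and every probability measure $\nu=f\pi$,
\[
\nu(Z\ge1)\le Z[\beta]+C\,I(f).
\]
\end{theorem}

The error term depends neither on the length of the chains described by $w$, nor on their number, nor on their location.

\begin{remark}
The planar case and large activities are not covered. We also do not prove that $X_0(t)/t$ converges for fixed $\lambda$; Theorem~\ref{th2} locates all its limit points up to $o(\lambda)$.
\end{remark}

\subsection{Strategy of proof}

Let $f\pi$ be the law of the environment averaged over $[0,t]$. Its entropy may a priori grow like $\lambda^2t$, so we work with its Fisher information.

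\medbreak
\textbf{Step 1: Time reversal.} Comparing the forward and backward Brownian motions, as in~\cite{LZ,Fo}, gives $I(f)=O(\lambda^2)$ uniformly in $t$ and expresses the velocity through $\nabla f$. It then suffices to show that $f\pi\to\pi$ locally and that the limit points of $\nabla f/\lambda$ lie in $\mathcal H_0$.

\medbreak
\textbf{Step 2: Transport through finite clusters.} An additional sphere can be carried to infinity by opening, then closing, each cluster it meets. The cost is finite for $d\ge3$ if the clusters are not too large. Transience plays the same role in~\cite{Lo1}; for deformations of hard-core configurations along clusters, see~\cite{Ri}.

\medbreak
\textbf{Step 3: Long chains remain improbable.} A sphere which cannot be carried away cheaply is obstructed by a cluster lying further out. We stack such obstructions into weighted towers, so that half of the weight lies on towers whose top can be removed. Each removal gains a factor of order $z$. This is inspired by the exterior condition for kinetically constrained models~\cite{MT}.

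\medbreak
\textbf{Step 4: Localisation.} We condition $(f-1)/\lambda$ on a ball of radius of order $R$, truncate it, and average over the radius and the centre of the ball. This adapts the treatment of closed forms in~\cite{VY}. Steps 2 and 3 bound the boundary terms uniformly in $R$.

\section{Reduction to a static problem}\label{sec:rev}

The proof of Theorems~\ref{th1} and~\ref{th2} is split into the following two propositions, established in Section~\ref{sec:static}, and the time-reversal argument of this section. In both, $f$ is any probability density with $I(f)\le2\lambda^2$.

\begin{proposition}\label{pa}
If $F$ depends only on the spheres in $B(0,\ell)$, $\ell\ge1$, then $|E[(f-1)F]|\le C\ell^d\lambda\|F\|_\infty$.
\end{proposition}

\begin{proposition}\label{pb}
For $R$ large and $\lambda\le\lambda_0(R)$, there is $\varphi\in\mathcal S$ with $E|\nabla\varphi|^2\le C$ such that, for every field $\psi$ local in $B(0,R-1)$,
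\[
\big|E[\psi\cdot\nabla\varphi]-\lambda^{-1}E[\psi\cdot\nabla f]\big|\le CR^{-1}\sup|\psi| .
\]
\end{proposition}

\subsection{Forward and backward martingales}

Fix $t$. Passing to Palm measures in Proposition~\ref{known} shows that, under $\PP$, the reversed system $(X_i(t-s)-X_0(t))_{i,s}$ has the same law as the original one, up to relabelling the untagged spheres. Thus $\eta_s$ has law $\pi$ for all $s$, and the reversed system solves $(\mathcal S^0)$ with its own Brownian motions $\hat W_i$ and the reversed local times.

For a bounded local field $\psi$, let
\[
M^\psi:=\sum_i\int_0^t\psi_{X_i(s)-X_0(s)}(\eta_s)\cdot dW_i(s),
\]
and let $\hat M^\psi$ be the same functional of the reversed system. Apply It\^o's formula in both directions of time and subtract. The second-order terms and the local times cancel, so that for $\varphi\in\mathcal S$,
\begin{equation}\label{lz}
e_j\cdot X_0(t)=\tfrac12\big(M^{\mathbf e_j}-\hat M^{\mathbf e_j}\big),\qquad
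\varphi(\eta_t)-\varphi(\eta_0)=\tfrac12\big(M^{\nabla\varphi}-\hat M^{\nabla\varphi}\big).
\end{equation}
Suppose next that $\psi$ is smooth and that $\psi_x$ vanishes near every contact of the sphere $x$. Then $dW_i$ may be replaced by $dX_i$ in $M^\psi$. Forward and backward Riemann sums add up to minus the quadratic covariation, whence
\begin{equation}\label{dual}
M^\psi+\hat M^\psi=-\int_0^t\dv\psi(\eta_s)\,ds,\qquad\dv\psi:=\sum_{x\in\bar\eta}\nabla_x\cdot\psi_x .
\end{equation}

\subsection{Identification of the velocity}

We denote relative entropy by $\Ent$.

\begin{proposition}\label{pc}
Let $\lambda_n\downarrow0$ and $t_n\to\infty$. Let $\QQ_n$ be laws on paths over $[0,t_n]$ with $\Ent(\QQ_n|\PP^{\lambda_n})=o(\lambda_n^2t_n)$. Then $\EE_{\QQ_n}[X_0(t_n)]/(\lambda_nt_n)\to\Ds\,e_1$.
\end{proposition}

\begin{proof}
We drop the index $n$. Let $\nu=f\pi$ be the law of $\eta_s$ under $\QQ$, averaged over $s\in[0,t]$. The entropy inequality applied to exponential martingales under $\PP^\lambda$, and optimised over multiples of $\psi$, gives
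\[
\big|\EE_\QQ M^\psi-\lambda t\,\nu(\psi\cdot\mathbf e_1)\big|^2\le2t\Ent(\QQ|\PP^\lambda)\,\nu(|\psi|^2).
\]
By the Riesz theorem, there is a field $v$ with $\EE_\QQ M^\psi=t\,\nu(\psi\cdot v)$ and $\nu(|v-\lambda\mathbf e_1|^2)=o(\lambda^2)$. In particular,
\[
\Ent(\QQ|\PP)=\Ent(\QQ|\PP^\lambda)+\lambda\EE_\QQ M^{\mathbf e_1}-\lambda^2t/2=(\tfrac12+o(1))\lambda^2t .
\]
The same argument for the backward martingales under $\PP$ gives a field $\hat v$ with $\EE_\QQ\hat M^\psi=t\,\nu(\psi\cdot\hat v)$ and $\nu(|\hat v|^2)\le(1+o(1))\lambda^2$.

By~\eqref{dual}, $\nu(\dv\psi)=-\nu(\psi\cdot(v+\hat v))$. Take for $\psi$ the integral over all translations of a smooth local laboratory field, compactly supported in $x_0$ and vanishing near contacts. The identity then says that $\nabla f=f(v+\hat v)$ weakly. Hence $I(f)=\frac14\nu(|v+\hat v|^2)\le2\lambda^2$ for large $n$.

Apply Proposition~\ref{pb} with $R\to\infty$ slowly. Bounded sets of $\mathcal H_0$ are weakly precompact. So, along a subsequence of any given subsequence, there is $\omega\in\mathcal H_0$ with $E[\psi\cdot\nabla f]/(2\lambda)\to E[\psi\cdot\omega]$ for all bounded local $\psi$. With Proposition~\ref{pa}, this yields
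\[
\frac{\EE_\QQ[M^\psi-\hat M^\psi]}{2\lambda t}=\frac1\lambda E\big[\psi\cdot(fv-\tfrac12\nabla f)\big]\longrightarrow E[\psi\cdot(\mathbf e_1-\omega)] .
\]
For $\varphi\in\mathcal S$, the variable $\varphi(\eta_t)-\varphi(\eta_0)$ is bounded and centred under $\PP$. By Pinsker's inequality its mean under $\QQ$ is $O(\lambda\sqrt t)=o(\lambda t)$. So~\eqref{lz} shows that $\mathbf e_1-\omega\perp\mathcal H_0$, that is, $\omega$ is the orthogonal projection of $\mathbf e_1$ on $\mathcal H_0$. Finally take $\psi=\mathbf e_j$. The limit $E[\mathbf e_j\cdot(\mathbf e_1-\omega)]$ equals $\Ds$ for $j=1$, and vanishes for $j\ne1$ by reflection symmetry.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
The first limit is Proposition~\ref{pc} with $\QQ_n=\PP^{\lambda_n}$. Write $Y=e_1\cdot X_0(t)$. Time reversal changes the sign of $Y$ and exchanges $M^{\mathbf e_1}$ and $\hat M^{\mathbf e_1}$. Thus~\eqref{lz} gives $\EE[Y^2]=\EE[YM^{\mathbf e_1}]=\lim_{\lambda\downarrow0}\EE^\lambda[Y]/\lambda$, and the second limit follows from the first.
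\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
Suppose that the bound fails for each $c=1/n$, at some $(\lambda_n,t_n)$. Then one of the $2d$ events $\{\pm e_j\cdot(X_0(t_n)/(\lambda_nt_n)-\Ds e_1)>\eps/\sqrt d\}$ has probability at least $e^{-\lambda_n^2t_n/n}$. Conditioning $\PP^{\lambda_n}$ on it contradicts Proposition~\ref{pc}.

The Borel--Cantelli lemma gives the almost sure statement along integer times $k$. By the cancellation behind~\eqref{lz}, the oscillation of $X_0$ on $[k,k+1]$ is bounded by those of two Brownian motions. It exceeds $k^{2/3}$ with $\PP$-probability at most $Ce^{-k^{4/3}/C}$. These probabilities remain summable under $\PP^\lambda$, by the Cauchy--Schwarz inequality, since the Girsanov density has second moment $e^{\lambda^2(k+1)}$.
\end{proof}

\section{Long chains out of equilibrium}\label{sec:chain}

In this section $\nu=f\pi$ is a probability measure with $I:=I(f)<\infty$, and $g:=\sqrt f$.

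\subsection{Carrying a sphere to infinity}

Put $r:=6d$. For $c\in\Z^d$, let $Q_c:=c+[-1,1]^d$, and let $n_c$ be the number of points of $\bar\eta$ joined to $c$ by a chain with links shorter than $r$. An \emph{animal} is a finite set of cells which is connected when cells at distance less than $5r$ are declared adjacent. The number of animals of size $n$ containing a given cell grows at most exponentially in $n$. By~\eqref{eqchain}, $n_c$ therefore has an exponential tail under $\pi$, uniformly in $c$.

Let $\sigma_\eta$ be the sum of the surface measures of the spheres $\partial B(x,1)$, $x\in\bar\eta$, and let $m_\eta(dy):=dy+\sigma_\eta(dy)$. Note that $m_\eta(Q_c)\le C$. For almost every $\eta$ and $\sigma_\eta$-almost every free $y$, the configuration $\eta\cup y$ has exactly one contact. It is a smooth boundary point of the allowed set, and values there are understood as Sobolev traces. Finally, let $\mathcal K:=\{k\in\Z^d:k_1\ge|k_j|\text{ for all }j\}$ and $\langle k\rangle:=1+|k|$.

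The next lemma is proved in Section~\ref{app1}. One should think of $u_c$ as the value of $g$ after a sphere has been forced into $Q_c$.

\begin{lemma}\label{transport}
There are functions $u_c(\eta)$, $c\in\Z^d$, such that, with
\[
\delta_c:=\sum_{|c'-c|=1}(u_c-u_{c'})^2+\int_{Q_c}\un_{y\text{ free}}\,(g(\eta\cup y)-u_c)^2\,m_\eta(dy),\qquad
\Xi:=\sum_c4^{-n_c}\delta_c,
\]
the following hold.
\begin{itemize}
\item[(i)] $E\,\Xi\le CI$.
\item[(ii)] Almost surely, for either sign, $|u_c-g|\le C\sum_{k\in\mathcal K}\langle k\rangle^{1-d}\delta_{c\pm k}^{1/2}$.
\item[(iii)] If $n_c=0$, all points of $Q_c$ are free and $u_c$ is the mean of $g(\eta\cup y)$ over $Q_c$.
\end{itemize}
\end{lemma}

Call $|y_1|$ the \emph{height} of $y\in\R^d$. Let $s_0$ be a large constant depending only on $d$. For a cell $b$, let $\mathcal A(b)$ be the set of animals $\Gamma$ whose cells all lie within distance $16^{|\Gamma|}s_0$ of $b$. We take $\beta$ so small that
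\begin{equation}\label{half}
\sum_{\Gamma\in\mathcal A(b)}\beta^{|\Gamma|}\le\frac12 .
\end{equation}

\begin{definition}[Exposed points]
A point $y\in b$ is \emph{exposed} if no $\Gamma\in\mathcal A(b)$ is occupied by points which are all higher than $y$.
\end{definition}

A sphere at an exposed point can be removed at bounded cost, however large the cluster below it may be. This is the content of the following lemma, proved in Section~\ref{app2}.

\begin{lemma}\label{exit}
There is a function $\Xi'(\eta)$ with $E\,\Xi'\le CI$ such that, almost surely, for every $\kappa:\R^d\to[0,\infty]$ whose restriction to each cell depends only on $y_1$,
\[
\int\un_{y\text{ exposed}}\,(\Delta_yg)^2\,\kappa(y)\,dy\le\Xi'\int\kappa(y)\,dy .
\]
\end{lemma}

\subsection{Proof of Theorem~\ref{th3}: towers of obstructions}

We may assume that $Z[\beta]\le1$, and that the points of $\eta$ have distinct heights. Let $q_b(s)$ be the fraction of the volume of the cell $b$ at height greater than $s$. For any non-empty finite set $\Gamma$ of cells,
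\begin{equation}\label{lowest}
\sum_{b\in\Gamma}\int_b\un_{|y_1|>s}\prod_{b'\in\Gamma\setminus b}q_{b'}(|y_1|)\,dy=d^{-d}\prod_{b\in\Gamma}q_b(s).
\end{equation}
To see this, place an independent uniform point in each cell, and decompose the event that all are higher than $s$ according to the lowest one.

A \emph{block} is a pair $(\Gamma,P)$, where $\Gamma$ is a finite set of cells and $P$ is a non-empty set of points in distinct cells of $\Gamma$. Its \emph{top} is the highest point of $P$. If the top has height $s$, the weight of the block is
\[
\prod_{b\in\Gamma,\ b\cap P=\emptyset}\beta\,q_b(s).
\]
In particular, a completely filled block has weight $1$. A \emph{tower} is a sequence of blocks $(\Gamma_1,P_1),\dots,(\Gamma_k,P_k)$, $k\ge1$, with the following property. If $y$ is the top of block $i<k$ and $b$ is its cell, then $\Gamma_{i+1}\in\mathcal A(b)$ and all points of $P_{i+1}$ are higher than $y$. The weight of the tower is $2^{k-1}w(\Gamma_1)$ times the product of the weights of its blocks, and its top is that of the last block.

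Let $\LL(\eta)$ be the total weight of the towers with all points in $\eta$. It is increasing in $\eta$, and $\LL\ge Z$. For $y\in\R^d$, let $\kappa(\eta,y)$ be the total weight of the towers with top $y$ and all other points in $\eta$. On each cell, it depends on $y$ only through $y_1$.

\medbreak
\emph{There is little room for one more point.} Deleting the top of a tower, and the last block if it becomes empty, leaves a tower or nothing. We integrate over the deleted point with~\eqref{lowest}.
\begin{itemize}
\item Towers with a single point contribute at most $\beta^{-1}Z[\beta]$.
\item Filling one more cell in the last block of a given tower contributes at most $\beta^{-1}$ times the weight of that tower.
\item Opening a new block on a given tower contributes at most $2\sum_{\Gamma\in\mathcal A(b)}\beta^{|\Gamma|-1}\le\beta^{-1}$ times its weight, by~\eqref{half}.
\end{itemize}
Therefore
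\begin{equation}\label{room}
\int\kappa(\eta,y)\,dy\le\beta^{-1}\big(Z[\beta]+2\LL(\eta)\big).
\end{equation}
If $\LL_j$ is the weight of the towers with $j$ points, the same count and~\eqref{gnz} give $E\LL_1\le z/\beta$ and $E\LL_{j+1}\le(2z/\beta)E\LL_j$. Hence $\LL<\infty$ almost surely.

\medbreak
\emph{Half of the weight has an exposed top.} If the top of a tower in $\eta$ is not exposed, we can append a completely filled block made of points of $\eta$. This operation is injective and doubles the weight. So these towers weigh at most $\LL/2$, and
\[
\LL(\eta)\le2\sum_{y\in\eta}\un_{y\text{ exposed}}\,\kappa(\eta\setminus y,y).
\]

\medbreak
\emph{Conclusion.} Let $T:=E[g^2\LL/(1+\LL)]\le1$. We use~\eqref{gnz}, the monotonicity of $\LL$, and $g(\eta\cup y)^2\le2g^2+2(\Delta_yg)^2$ for free $y$, to get
\[
T\le4z\,E\int\frac{\kappa(\eta,y)}{1+\LL(\eta)}\Big(g^2+\un_{y\text{ exposed}}(\Delta_yg)^2\Big)dy .
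\]
By~\eqref{room}, Lemma~\ref{exit} and $z\le\beta/16$, this is at most $\frac14Z[\beta]+\frac12T+\frac34E\,\Xi'$. Thus $\nu(Z\ge1)\le2T\le Z[\beta]+CI$. \qed

\subsection{The cost of inserting a sphere}\label{sec:insert}

For $R\ge1$ and $c\in\Z^d$, put
\[
S_c:=\sum_{k\in\Z^d}\frac{\langle k\rangle^{1-d}}{(1+|k|/R)^{3/2}}\,4^{n_{c+k}},\qquad
\Xi_c:=\sum_{k\in\Z^d}\langle k\rangle^{1-d}(1+|k|/R)^{3/2}\,4^{-n_{c+k}}\delta_{c+k}.
\]
Since $d\ge3$, the kernel in $\Xi_c$ is at most $1$, and its sum over any ball of radius $10R$ is at most $CR$. Lemma~\ref{transport} and the Cauchy--Schwarz inequality therefore give
\begin{equation}\label{cs}
\int_{Q_c}(\Delta_yg)^2\,m_\eta(dy)\le CS_c\,\Xi_c,\qquad E\,\Xi_c\le CI,\qquad\sum_{|c|\le10R}E\,\Xi_c\le CRI .
\end{equation}
The next estimate is deduced from Theorem~\ref{th3} in Section~\ref{app3}. Its proof fixes $\beta$, and hence $z_0$.

\begin{lemma}\label{tail}
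There is $C_0$ such that $\nu(S_c>\tau)\le C\tau^{-2d-1}+CI$ for all $c$, all $R\ge1$ and all $\tau\ge C_0R$.
\end{lemma}

Assume now that $I\le2\lambda^2$ and that $\tau_0:=C_0R\le\tau_1:=\lambda^{-1/2}$. We have $|\Delta_yf|\le2g|\Delta_yg|+(\Delta_yg)^2$. Hence, for $y\in Q_c$,
\begin{equation}\label{split}
|\Delta_yf|\le2gY_0+Y_1+Y_2,
\end{equation}
where
\[
Y_0:=\un_{S_c\le\tau_0}|\Delta_yg|,\quad
Y_1:=\un_{S_c\le\tau_1}(\Delta_yg)^2+2\,\un_{\tau_0<S_c\le\tau_1}\,g|\Delta_yg|,\quad
Y_2:=\un_{S_c>\tau_1}|\Delta_yf| .
\]
Lemma~\ref{tail} gives $\nu(S_c\un_{\tau_0<S_c\le\tau_1})\le CR^{-2d}+C\lambda^{3/2}$ and $\nu(S_c>\tau_1)\le C\lambda^2$. With~\eqref{cs}, we obtain
\begin{equation}\label{y01}
\sum_{|c|\le10R}E\int_{Q_c}Y_0^2\,dm_\eta\le CR^2\lambda^2,\qquad
E\int_{Q_c}Y_1\,dm_\eta\le C\lambda\big(R^{-d}+\lambda^{1/2}\big).
\end{equation}
Since $S_c$ is increasing in $\eta$, formula~\eqref{gnz} shows that, for all $c$ and $c'$,
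\begin{equation}\label{y2}
E\Big[\un_{S_c>\tau_1}\int_{Q_{c'}}\un_{y\text{ free}}\big(f(\eta)+f(\eta\cup y)\big)dy\Big]\le C\,\nu(S_c>\tau_1)\le C\lambda^2 .
\end{equation}

\section{States with small Fisher information}\label{sec:static}

We need the following standard covariance bound, in the spirit of~\cite{BCC}. A proof is included in Section~\ref{app4}.

\begin{lemma}\label{cov}
Consider $\pi$ conditioned on the configuration outside $V$, where $V$ is a ball, the complement of a ball, or $\R^d$. Let $F$ be bounded and depend only on the spheres in a bounded set $A$, and let $H$ be integrable. Then
\begin{equation}\label{cov1}
|\Cov(F,H)|\le4\|F\|_\infty\int_Ve^{-\dist(y,A)}E|\Delta_yH|\,dy .
\end{equation}
If $V$ is a ball, there is $U$ with $\Cov(F,H)=z\int_VE[\Delta_yU\,\Delta_yH]\,dy$, where $|\Delta_yU|\le4\|F\|_\infty$ and $z\int_VE(\Delta_yU)^2dy\le2EF^2$.
\end{lemma}

\subsection{Proof of Proposition~\ref{pa}: local convergence}

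We may assume that $\lambda$ is small. Take $R=1$ in Section~\ref{sec:insert}. By~\eqref{cs}--\eqref{y2}, $\int_{Q_c}E|\Delta_yf|\,dy\le C\lambda$ for every $c$. It remains to apply~\eqref{cov1} with $V=\R^d$ and $H=f$. \qed

\subsection{The marginal on a large ball}

From now on, $R$ is large and $\lambda$ is small depending on $R$. We work in the laboratory frame, with the tagged sphere at $x_0\in B(0,R)$. For fixed $x_0$, we keep the notation $\eta,E,Q_c,\dots$ for the objects translated by $x_0$. Let $\F_\ell$ be generated by the spheres in $B_\ell:=B(0,\ell)$, and put
\[
h:=\lambda^{-1}E[f-1\mid\F_{5R}],\qquad H:=\max(-R^2,\min(h,R^2)).
\]

\begin{lemma}\label{size}
Uniformly in $x_0$,
\[
E\int_{B_{4R}}(\Delta_yH)^2\,m_\eta(dy)\le CR^2,\qquad EH^2\le CR^2,\qquad E\big[|h|\un_{|h|\ge R^2}\big]\le C .
\]
\end{lemma}

\begin{proof}
For $j\in\{4,6\}$, write $\F=\F_{(j+1)R}$ and $h_j:=\lambda^{-1}E[f-1\mid\F]$, so that $h=h_4$. Adding a sphere at $y\in B_{jR}$ does not change the conditional law outside $B_{(j+1)R}$. Thus $\Delta_yh_j=\lambda^{-1}E[\Delta_yf\mid\F]$. We use~\eqref{split} with the lattice point $c$ nearest to $y$, and get $|\Delta_yh_j|\le A_j+A_j'$, where
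\[
A_j:=2\lambda^{-1}E[Y_0^2\mid\F]^{1/2},\qquad A_j':=A_j|\lambda h_j|^{1/2}+\lambda^{-1}E[Y_1+Y_2\mid\F].
\]
Proposition~\ref{pa} gives $E|h_j|\le CR^d$. By~\eqref{y01} and~\eqref{y2}, for small $\lambda$,
\begin{equation}\label{AA}
E\int_{B_{jR}}A_j^2\,dm_\eta\le CR^2,\qquad E\int_{B_{jR}}A_j'\,dy\le C .
\end{equation}

The second bound also holds with $\sigma_\eta$ in place of $dy$, except possibly for the term $Y_2$. To treat it, let $\mathcal G$ be the event that $n_c\le\sqrt R$ for all cubes $Q_c$ meeting $B_{4R}$, and that $n_{c'}=0$ for one of them. This event belongs to $\F_{5R}$, and $\pi(\mathcal G^c)\le Ce^{-\sqrt R/C}$. Indeed, $n_c$ has an exponential tail, and a ball of radius $r$ away from the tagged sphere is empty with conditional probability at least $1/C$, given its complement. On $\mathcal G$, join $c$ to $c'$ by a lattice path among these cubes and use Lemma~\ref{transport}(iii):
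\[
\int_{Q_c}(\Delta_yg)^2\,d\sigma_\eta\le C_R\,\Xi+C\int_{Q_{c'}}(\Delta_yg)^2\,dy .
\]
Since $|\Delta_yf|\le f+2(\Delta_yg)^2$, summing~\eqref{y2} over the possible $c'$ gives $E[\un_{\mathcal G}\int_{Q_c}Y_2\,d\sigma_\eta]\le C_R\lambda^2$. So $E[\un_{\mathcal G}\int_{B_{4R}}A_4'\,d\sigma_\eta]\le C$. We now use $(\Delta_yH)^2\le2A_4^2+4R^2A_4'$ on $\mathcal G$ and $|\Delta_yH|\le2R^2$ on $\mathcal G^c$. This proves the first claim.

Let $F$ be bounded and $\F_{5R}$-measurable. Let $h'$ be the conditional expectation of $h_6$ given the configuration outside $V=B_{6R}$. Then
\[
E[hF]=E[h_6F]=E\Cov(F,h_6\mid\eta\cap V^c)+\Cov(F,h').
\]
For the first term, we use the second part of Lemma~\ref{cov} and~\eqref{AA}. For the second, $\Delta_yh'=0$ on $V$, so~\eqref{cov1} and~\eqref{gnz} bound it by $CR^{2d}e^{-R}\|F\|_\infty$. Altogether,
\begin{equation}\label{hF}
|E[hF]|\le CR\,(EF^2)^{1/2}+C\|F\|_\infty .
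\end{equation}
The choice $F=H$, for which $H^2\le hH$, gives $EH^2\le CR^2$, and hence $\pi(|h|\ge R^2)\le CR^{-2}$. The choice $F=\operatorname{sign}(h)\un_{|h|\ge R^2}$ then gives the last claim.
\end{proof}

\subsection{Proof of Proposition~\ref{pb}: approximation by a local gradient}

Let $\nabla'$ be the gradient with respect to the spheres in $B_{4R}$, the tagged one included. These spheres do not affect the conditional law outside $B_{5R}$, so
\begin{equation}\label{gradH}
\nabla'H=\un_{|h|<R^2}\,\lambda^{-1}E[\nabla'f\mid\F_{5R}].
\end{equation}
On $\{|h|<R^2\}$ we have $E[f\mid\F_{5R}]\le2$. As $\nabla f=2g\nabla g$, it follows that $E|\nabla'H|^2\le16$. Define
\[
G_\ell:=E[H\mid\F_\ell],\qquad G:=\frac1R\int_{2R}^{3R}G_\ell\,d\ell .
\]

\emph{Boundary terms.} For $|y|\ge\ell$, put
\[
\Theta_\ell(y):=E\big[\un_{y\text{ free}}(H(\eta\cup y)-G_\ell)\mid\F_\ell\big]=E[\Delta_yH\mid\F_\ell]+\Cov(\un_{y\text{ free}},H\mid\F_\ell).
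\]
By~\eqref{cov1} and Jensen's inequality,
\begin{equation}\label{theta}
\Theta_\ell(y)^2\le2E[(\Delta_yH)^2\mid\F_\ell]+C\int e^{-|y-y'|}E[(\Delta_{y'}H)^2\mid\F_\ell]\,dy' .
\end{equation}
The function $G_\ell$ is a ratio of two integrals over the outer configurations avoiding the balls $B(x,1)$ around the inner spheres $x$. Moving $x$ moves the boundary of the domain of integration. Thus, for $x\in B_\ell$,
\[
\nabla_xG_\ell=E[\nabla_xH\mid\F_\ell]+z\int_{\partial B(x,1)\setminus B_\ell}(x-y)\,\Theta_\ell(y)\,\sigma_\eta(dy).
\]
Moreover, when a sphere enters $B_\ell$ at $x$, the function $G_\ell$ jumps by $\Theta_\ell(x)/\pi(x\text{ free}\mid\F_\ell)$, evaluated without that sphere. The denominator is at least $1-z|B(0,1)|\ge\frac12$ whenever $x$ is compatible with the inner spheres.

After integration over $\ell$, the jumps become absolutely continuous. So $G$ has a weak gradient,
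\[
\nabla_xG=\frac1R\int_{2R}^{3R}\un_{|x|<\ell}\,E[\nabla_xH\mid\F_\ell]\,d\ell+\rho_x ,
\]
where $\rho_x=0$ for $|x|<2R-1$. For a given $x$, the surface integral is non-zero only if $|x|<\ell<|x|+1$. The Cauchy--Schwarz inequality, with~\eqref{gnz} for the jump term, therefore gives
\[
E|\rho|^2\le\frac C{R^2}\int_{2R}^{3R}E\int_{|y|\ge\ell}\Theta_\ell(y)^2\,\sigma_{\eta\cap B_\ell}(dy)\,d\ell+\frac C{R^2}\int_{B_{3R}\setminus B_{2R}}E\,\Theta_{|x|}(x)^2\,dx .
\]
The measure $\sigma_{\eta\cap B_\ell}\le\sigma_\eta$ is $\F_\ell$-measurable and carried by $B_{\ell+1}$. We insert~\eqref{theta}, integrate over $\ell$, and bound $|\Delta_{y'}H|$ by $2R^2$ outside $B_{4R}$. By Lemma~\ref{size},
\[
E|\rho|^2\le\frac C{R^2}E\int_{B_{4R}}(\Delta_yH)^2\,dm_\eta+CR^{d+2}e^{-R/2}\le C .
\]
Hence $E|\nabla G|^2\le C$ and $EG^2\le CR^2$, uniformly in $x_0$.

\medbreak
\emph{Averaging over the centre.} Let $\chi$ be a smooth probability density supported in $B(0,1)$, let $\chi_R:=R^{-d}\chi(\cdot/R)$, and define a bounded local function of the environment by
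\[
\varphi(\eta):=\int\chi_R(x_0)\,G(x_0,\eta+x_0)\,dx_0 .
\]
Its weak gradient is $\int\chi_R\nabla G\,dx_0$, plus the vector $\int G\,\nabla\chi_R\,dx_0$ at the tagged sphere. Since $\int|\nabla\chi_R|\le C/R$, we get $E|\nabla\varphi|^2\le C$.

Let $\psi$ be local in $B(0,R-1)$, with $|\psi|\le1$. Its translate by $x_0$ involves only spheres in $B_{2R-1}$, so $E[\psi\cdot\nabla G]=E[\psi\cdot\nabla'H]$. By~\eqref{gradH}, this differs from $\lambda^{-1}E[\psi\cdot\nabla f]$ by at most
\[
2\lambda^{-1}I(f)^{1/2}\,\nu(|h|\ge R^2)^{1/2}\le C(R^{-2}+R^d\lambda)^{1/2}\le C/R .
\]
Next, $E[\psi_0G]=E[\psi_0H]=\lambda^{-1}E[\psi_0(f-1)]+O(1)$, by Lemma~\ref{size}. The main term does not depend on $x_0$, and $\int\nabla\chi_R=0$. So the additional vector contributes $O(1/R)$, and $\varphi$ satisfies the required estimates.

\medbreak
\emph{Smoothing.} It remains to replace $\varphi$ by an element of $\mathcal S$. Let $\varphi_\eps(\eta)$ be the mean of $\varphi(\{(1+\eps)x+\eps\zeta_x:x\in\eta\})$, where the $\zeta_x$ are independent with a smooth density supported in $B(0,1/3)$. The perturbed configuration is strictly allowed, so $\varphi_\eps\in\mathcal S$. On allowed configurations in a fixed ball, the marginal of $\pi$ has a Lebesgue density bounded above and below. By continuity of dilations and translations in $L^2$, $\nabla\varphi_\eps\to\nabla\varphi$ in $\mathcal H$ as $\eps\to0$. \qed

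\appendix
\section{Proofs of the auxiliary lemmas}

\subsection{Proof of Lemma~\ref{transport}: opening a finite cluster}\label{app1}

For $p\in\R^d$ and $\theta:\bar\eta\to[0,1]$, let $\eta^{p,\theta}$ be obtained by pushing each $x\in\bar\eta$ to $x+\theta(x)\frac{x-p}{|x-p|}$ and adding a sphere at $p$. The image of $0$ remains tagged. Two points at distances $a,a'$ from $p$, seen under the angle $\alpha$, have squared distance $(a-a')^2+2aa'(1-\cos\alpha)$. Hence equal pushes never bring two spheres closer.

Let $\C_c$ be the set of points of $\bar\eta$ joined to $Q_c$ by a chain with links shorter than $4$. Put $\hat g_c(p):=g(\eta^{p,\un_{\C_c}})$, and let $u_c$ be the mean of $\hat g_c$ over $Q_c$. Claim (iii) is clear, since $n_c=0$ implies $\C_c=\emptyset$.

For $|c'-c|\le1$ and $s\in[0,1]$, we use three families of configurations:
\begin{itemize}
\item[(a)] $\theta=\un_{\C_{c'}}$, with $p\in Q_{c'}$;
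\item[(b)] $\theta=\un_{\C_c}+s\un_{\C_{c'}\setminus\C_c}$, or the same with $c,c'$ exchanged, with $p\in Q_c\cap Q_{c'}$;
\item[(c)] $\theta=s\un_{\C_c}$, with $p\in Q_c$ free.
\end{itemize}
All are allowed, because spheres pushed by different amounts were at least $4$ apart. The Jacobian of the push is $J=\prod_x(1+\theta(x)/|x-p|)^{d-1}\ge1$. We claim that, for each family, each $s$ and each $F\ge0$,
\begin{equation}\label{cv}
\sum_cE\Big[\un_{n_c=n}\int J\,F(\eta^{p,\theta},p)\,dp\Big]\le C\,3^n\,E\sum_{p\in\eta}F(\eta,p),
\end{equation}
where the arguments of $F$ are recentred at the tagged sphere.

By translation invariance, we may fix $p$ and integrate over the tagged sphere with $\Pi$ instead. The push is then a piecewise diffeomorphism of finitely many positions, in which $\Pi$ is Lebesgue measure. The image determines $c$ up to $C$ choices. Let $\mathcal N$ be the cluster of $p$ in the image, for links shorter than $2\sqrt d+6$. It contains every pushed sphere. Since $3\sqrt d+9\le r$, all its spheres other than $p$ are counted by $n_c$. Each was pushed by $0$, $s$ or $1$, so there are at most $C3^n$ preimages. With~\eqref{gnz}, this proves~\eqref{cv}.

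For family (c), inequality~\eqref{cv} also holds with $\sigma_\eta(dp)\,ds$ in place of $dp$. Indeed, if $p$ touches $x$, then $(x-p,1+s)$ are polar coordinates for the image of $x$. That image is the sphere nearest to $p$, so $x$ and $s$ can be recovered.

The Poincar\'e and trace inequalities in a cube bound $\delta_c$ by a constant times
\[
\sum_{|c'-c|\le1}\Big(\int_{Q_{c'}}|\nabla\hat g_{c'}|^2dp+\int_{Q_c\cap Q_{c'}}(\hat g_c-\hat g_{c'})^2dp\Big)+\int_{Q_c}\un_{p\text{ free}}\,(g(\eta\cup p)-\hat g_c(p))^2\,m_\eta(dp).
\]
We write the last two differences as integrals over $s$, along (b) and (c). On $\{n_c=n\}$, the squared speed of these paths is at most $n$. In (a), when $p$ moves at unit speed, the squared speed is at most $1+\sum_{x\in\C_{c'}}|x-p|^{-2}$. This is at most $C(1+n)J$, since $d\ge3$ and at most one $x$ is closer than $1/2$ to $p$. The points $p=x$ are removable singularities for the Sobolev space $W^{1,2}$.

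Now apply~\eqref{cv} to $F=\un_{|\mathcal N|\le n+1}\sum_{x\in\mathcal N}|\nabla_xg|^2$, whose sum over $p$ is at most $(n+1)|\nabla g|^2$. We obtain $\sum_cE[\un_{n_c=n}\delta_c]\le C(n+1)^23^nI$, which gives (i).

Inequality~\eqref{cv} also gives $E[4^{-n_c}u_c^2]\le CEg^2$. For a local function $g$, we have $u_c=g$ with probability tending to $1$ as $|c|\to\infty$. By linearity and density, $u_c\to g$ in probability for our $g$ as well. So, along any fixed lattice path from $c$ to infinity, $|u_c-g|$ is almost surely at most the sum of the $\delta_{c'}^{1/2}$ over the path. Take the path through the points $c\pm(j,\lfloor j\vartheta\rfloor)$, $j\ge0$, in which the first coordinate is always changed first, with $\vartheta$ uniform in $[0,1]^{d-1}$. It stays in $c\pm\mathcal K$ and visits $c\pm k$ with probability at most $C\langle k\rangle^{1-d}$. Averaging gives (ii). \qed

\subsection{Proof of Lemma~\ref{exit}: exposed spheres can leave}\label{app2}

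Let $y$ be a free exposed point of a cell $b$. By symmetry, assume that $y_1\ge0$. Let $c$ be a lattice point nearest to the centre of $b+s_0e_1$.

For $k\in\mathcal K$, let $\ell:=|c+k-y|\ge s_0-1$ and $n:=\lceil\log_{16}(2\ell)\rceil$. If $s_0$ is large, the point $c+k$ is higher than $y$ by at least $\ell/(2\sqrt d)>rn$. Suppose that $n_{c+k}\ge n$. Then $n$ spheres, connected by links shorter than $2r$, lie within distance $rn$ of $c+k$. They are higher than $y$, hence untagged, and lie within distance $2\ell\le16^n$ of $y$. This contradicts the exposure of $y$. So $4^{n_{c+k}}\le(2\ell)^{1/2}\le C\langle k\rangle^{1/2}$, and Lemma~\ref{transport}(ii) gives
\[
(u_c-g)^2\le C\,\Xi\sum_k\langle k\rangle^{2-2d+1/2}\le C\,\Xi ,
\]
the series being finite for $d\ge3$.

Next, by exposure with $|\Gamma|=1$, every sphere within distance $16s_0$ of $y$ has first coordinate at most $y_1$. The points $y+se_1$, $0\le s\le s_0+2$, are therefore free, and they cross $Q_c$. Writing $g_s:=g(\eta\cup(y+se_1))$, we have
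\[
(g_0-u_c)^2\le C\int_0^{s_0+2}\Big(|\partial_sg_s|^2+\un_{y+se_1\in Q_c}(g_s-u_c)^2\Big)ds .
\]
Integrate over the free exposed points of the section of $b$ at fixed $y_1$, and use $\delta_c\le C\,\Xi$ if there are any. The mean of $\un_{y\text{ exposed}}(\Delta_yg)^2$ over the section is then at most
\[
\Xi':=C\,\Xi+C\int\un_{p\text{ free}}\,|\nabla_pg(\eta\cup p)|^2\,dp .
\]
Finally, $E\,\Xi'\le CI$ by Lemma~\ref{transport}(i) and~\eqref{gnz}. \qed

\subsection{Proof of Lemma~\ref{tail}: expensive surroundings are improbable}\label{app3}

Let $a_k\le1$ be the kernel in $S_c$, so that $\sum_ka_k\le CR$. The untagged spheres counted by $n_{c+k}$ are connected by links shorter than $3r$. They lie in a single maximal occupied animal, which is within distance $2r$ of $c+k$. Hence
\[
S_c\le CR+\sum_{\Gamma\text{ maximal occupied animal}}\phi(\Gamma),\qquad
\phi(\Gamma):=4^{|\Gamma|+1}\sum_{k:\,\dist(c+k,\Gamma)\le2r}a_k .
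\]
Let $q:=4d+4$. We have $\phi(\Gamma)\le C|\Gamma|4^{|\Gamma|}$. So, if $\beta$ is small depending on $d$, then $\sum_\Gamma\phi(\Gamma)^j\beta^{|\Gamma|}\le CR$ for $j=1$ and $j=q$, the sum running over all animals. Consider
\[
Z:=\tau^{-q/2}\sum_\Gamma\phi(\Gamma)^q\un_{\Gamma\text{ occupied}}+\frac1{e^{\sqrt\tau/2}-1}\sum_{\{\Gamma_i\}}\prod_i\frac{2\phi(\Gamma_i)}{\sqrt\tau}\un_{\Gamma_i\text{ occupied}},
\]
where the second sum runs over the non-empty finite families of disjoint animals.

If $C_0$ is large and $S_c>\tau\ge C_0R$, the sum of $\phi$ over the maximal occupied animals exceeds $\tau/2$. Either one of them has $\phi>\sqrt\tau$, or $\prod(1+2\phi/\sqrt\tau)\ge e^{\sqrt\tau/2}$. In both cases $Z\ge1$. On the other hand,
\[
Z[\beta]\le CR\,\tau^{-q/2}+C\exp\big(CR/\sqrt\tau-\sqrt\tau/2\big)\le C\tau^{-2d-1}.
\]
Theorem~\ref{th3} completes the proof. \qed

\subsection{Proof of Lemma~\ref{cov}: covariances}\label{app4}

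Let $V$ be bounded. Consider the process in which each sphere in $V$ dies at rate $1$, and spheres are born at free points of $V$ at rate $z$. It is reversible for the conditional measure, with Dirichlet form $z\int_VE[\Delta_yF\Delta_yH]\,dy$. Denote its semigroup by $(P_s)$.

Couple two copies by using the same proposed births and the same lifetimes. A discrepancy dies at rate $1$, and a new one can only be born within distance $1$ of an existing one. Suppose that $e\,z|B(0,1)|\le\frac12$. Then the expected number of discrepancies, and the expected sum of $e^{-\dist(\cdot,A)}$ over them, both decay at rate at least $\frac12$. So the spectral gap is at least $\frac12$, and $|\Delta_yP_sF|\le2\|F\|_\infty e^{-\dist(y,A)-s/2}$. The function $U:=\int_0^\infty(P_sF-EF)\,ds$ has the stated properties, and~\eqref{cov1} follows.

For unbounded $V$, exhaust it by bounded sets. By tail triviality, the conditional expectations of $F$ given the configuration outside these sets converge boundedly to the mean of $F$, so~\eqref{cov1} passes to the limit. \qed

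\end{document}
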